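\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\Ht}{\mathcal H}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}

\begin{document}

\title[Backward uniqueness for the Stefan problem]{Backward uniqueness for the Stefan problem\\ through singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for the one-phase Stefan problem in a bounded container with known boundary data, the temperature at a single time determines the entire past, including the initial shape of the ice. The result holds in every dimension, for solutions with no waiting time, and nothing is assumed on the singularities or on the changes of topology. In particular, ice that has completely melted is still determined by the temperature that it leaves in an arbitrarily small ball.

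The main step is a local theorem at singular points of any type: the temperature at the singular time determines the solution of the associated obstacle problem at that time, and hence its blow-up. We also show that backward uniqueness fails in the presence of a mushy region.
\end{abstract}

\maketitle

\section{Introduction}

The one-phase Stefan problem is the basic model for a piece of ice melting in water. With all physical constants equal to one, the temperature $\theta\geq0$ is a weak solution of
\begin{equation}\label{eq:stefan}
\p_t\big(\theta+\chi_{\{\theta>0\}}\big)=\Delta\theta,
\end{equation}
and the ice at time $t$ is the set $E_t:=\{\theta(\cdot,t)=0\}$. In the region initially covered by ice, the Duvaut transform $u=\int_0^t\theta$ solves the parabolic obstacle problem \cite{Duv73}
\begin{equation}\label{eq:obstacle}
\Delta u-u_t=\chi_{\{u>0\}},\qquad u\geq0,\qquad u_t>0\ \text{ in }\{u>0\}.
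\end{equation}

The ice may break, be pierced, or disappear, and a large part of the theory concerns these events:
\begin{itemize}
\item The interface is smooth outside a closed set of singular points. At each of them, $u$ is asymptotic to a nonnegative quadratic form $p_2$, the blow-up \cite{Caf77,KN77,Bla06}.
\item The singular set has parabolic dimension at most $n-1$, and for $n\leq4$ it is empty at almost every time \cite{FRS24,Col25}.
\item Where $p_2$ is positive definite, Fioravanti, Ros-Oton and Torres-Latorre \cite{FRT25} bounded the extinction rate from above and from below. In the plane, their bounds are close to the rate of radial solutions \cite{HV97,HR19,KW26}.
\end{itemize}

Up to constants, the bounds in the last item are the same for all solutions, while $p_2$ is not. Moreover, as soon as the ice is gone, the temperature is real analytic in space. This raises the question of how much of a solution survives a singularity. Can two different pieces of ice leave exactly the same temperature behind?

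The purpose of this paper is to show that they cannot, whatever the dimension and the type of singularity.

\subsection{Backward uniqueness}

Let $\Omega\subset\R^n$, $n\geq1$, be a bounded smooth domain. A \emph{melting solution} is a nonnegative weak solution $\theta\in C(\overline\Omega\times[0,T])$ of \eqref{eq:stefan} such that the sets $E_t\subset\overline\Omega$ are nonincreasing in $t$ and
\begin{equation}\label{eq:nowait}
\p E_t\subset\Omega\cap\operatorname{int}E_0\qquad\text{for all }t\in(0,T].
\end{equation}
Here, boundary and interior are relative to $\overline\Omega$. Condition \eqref{eq:nowait} says that the interface does not touch the wall and has no waiting time. This is the usual setting, in which \eqref{eq:obstacle} holds near the whole interface. It covers, for instance, a compact piece of ice with smooth boundary in a container whose wall is insulated or kept at a positive temperature.

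\begin{thm}\label{thm:main}
Let $\theta^1$ and $\theta^2$ be melting solutions in $\Omega\times[0,T]$ with the same Dirichlet data, or the same Neumann data, on $\p\Omega\times[0,T]$. If
\[\theta^1(\cdot,T)=\theta^2(\cdot,T)\quad\text{in }\Omega,\]
then $\theta^1=\theta^2$ in $\Omega\times[0,T]$. In particular, the initial pieces of ice coincide.
\end{thm}

We do not assume that the singular points are isolated or nondegenerate, nor that there are finitely many singular times, nor that any ice is left at time $T$. Often a much smaller measurement is enough.

\begin{cor}\label{cor:ball}
Let $\theta^1$ and $\theta^2$ be melting solutions with the same boundary data, and assume that $\{x\in\Omega:\theta^i(x,T)>0\}$ is connected for $i=1,2$, as happens when all the ice has melted. If $\theta^1(\cdot,T)=\theta^2(\cdot,T)>0$ in some ball, then $\theta^1=\theta^2$ in $\Omega\times[0,T]$.
\end{cor}

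\subsection{The temperature at a singular time}

The difficulty in Theorem \ref{thm:main} is that $\theta(\cdot,T)$ only gives the Laplacian of $u(\cdot,T)$. Thus, two solutions with the same temperature have Duvaut transforms that differ by a harmonic function. Near a piece of ice of positive volume this function is zero. But where the ice is vanishing it could a priori be nonzero; for instance, its quadratic part is the difference of the two blow-ups. Our main local result rules this out. We write $Q_r:=B_r\times(-r^2,0]$.

\begin{thm}\label{thm:local}
Let $u^1$ and $u^2$ be solutions of \eqref{eq:obstacle} in $Q_1$, with $u^1(0,0)=0$. If
\[\p_tu^1(\cdot,0)=\p_tu^2(\cdot,0)\quad\text{in }B_1,\]
then $u^1(\cdot,0)=u^2(\cdot,0)$ in $B_1$.
\end{thm}

No boundary condition is imposed here. At a singular point, it follows that $p_2$ is determined by the temperature at the singular time. For example, if this temperature is radial near the point, then $p_2=|x|^2/2n$.

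The second ingredient is a log-convexity estimate, Proposition \ref{prop:logconvex}, which is not affected by singularities. Applied to two solutions of \eqref{eq:obstacle} in $\Omega\times[0,T]$ with the same boundary data, and with $u^i$, $\p_tu^i$ continuous up to the boundary, it shows that $w=u^1-u^2$ satisfies
\[\|w(\cdot,t)\|_{L^2(\Omega)}\leq\|w(\cdot,0)\|_{L^2(\Omega)}^{1-t/T}\,\|w(\cdot,T)\|_{L^2(\Omega)}^{t/T}.\]

\subsection{The role of the assumptions}

Backward uniqueness is false for several close relatives of \eqref{eq:stefan}. Without monotonicity in time, $(-t)_+$ and $0$ are two solutions of the parabolic obstacle problem that merge. In the quasi-static approximation, the temperature after extinction depends only on the boundary data at that time. It also fails for the enthalpy form of \eqref{eq:stefan} if we allow a mushy region, that is, values of the enthalpy in $(0,1)$.

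\begin{prop}\label{prop:mushy}
There are two nonnegative weak solutions of $\p_te=\p_{xx}(e-1)_+$ in $(0,3)\times[0,1]$ with the same Dirichlet data for the temperature $(e-1)_+$ and the same enthalpy at $t=1$, whose temperatures do not agree.
\end{prop}

We do not know whether Theorem \ref{thm:main} holds across waiting times, or for the two-phase problem. Also, Theorem \ref{thm:local} is qualitative and gives no stability estimate, and we do not sharpen the rates of \cite{FRT25}.

\subsection{Earlier work and ideas of the proof}

Backward uniqueness for linear parabolic equations goes back to \cite{LM60,AN67}. For geometric flows, see \cite{Kot10} in the smooth case and \cite{DH25} for conical singularities. Inverse Stefan problems have been studied mostly in one dimension or for smooth interfaces \cite{Col74,Gol97,GMT22}. If the water fills the exterior of a compact subset of $\R^n$, the theorem of Escauriaza, Seregin and \v Sver\'ak \cite{ESS03} identifies two bounded temperatures in the unbounded component of the water. That argument is not available in a container, because a nontrivial caloric function may vanish both on the wall and at the final time. We are not aware of any earlier backward uniqueness result across the singularities of the Stefan problem in a container.

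Proposition \ref{prop:logconvex} follows the method of Agmon and Nirenberg \cite{AN67}. The observation that makes it work is that the difference of two solutions solves a heat equation whose potential, although very singular, is nonincreasing in time.

To prove Theorem \ref{thm:local}, we regard the ice as an obstacle that scatters the harmonic function $\phi=(u^1-u^2)(\cdot,0)$. Equality of the temperatures means that the scattered field vanishes at time $0$. We show that the ice is thin and almost convex, and we construct backward caloric functions that are close, on the ice, to a positive multiple of $\phi$. Testing against them, we find that the energy absorbed by the ice is negligible compared to itself, so $\phi=0$.

This is inspired by the principle that small sources always radiate \cite{BL21}, by Novikov's theorem on convex bodies with the same potential \cite{Nov38}, and by the test functions of the enclosure method \cite{Ike07}. The almost convexity of the ice is a finite difference version of the bound $(D^2u)_-\leq Cu_t$ of \cite[Section 3]{FRS24}. It is proved with the barrier of Caffarelli \cite{Caf78} that is also behind the lower bounds in \cite[Section 6]{FRT25}. No classification of singularities is used.

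\subsection{Organization of the paper}

Section \ref{sec:prelim} collects the tools that we need. We prove the log-convexity estimate in Section \ref{sec:logconvex} and construct the test functions in Section \ref{sec:test}. In Section \ref{sec:scales} we choose suitable scales and compare the two pieces of ice. The main results are proved in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Setting}

We write $x=(x',x_n)\in\R^{n-1}\times\R$ and $Q_r(x,t)=(x,t)+Q_r$, and we denote by $\p_p$ the parabolic boundary. The heat operator and its adjoint are
\[\Ht:=\Delta-\p_t,\qquad\Ht^*:=\Delta+\p_t.\]
If $z(\cdot,0)=0$ and $\varphi$ is smooth with compact support in $Q_r$ (which contains its top), then $\iint\varphi\,\Ht z=\iint z\,\Ht^*\varphi$.

Equation \eqref{eq:stefan} is understood in integrated form: $u=\int_0^t\theta$ satisfies
\begin{equation}\label{eq:integrated}
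\Delta u(\cdot,t)=e(\cdot,t)-e(\cdot,0)\quad\text{in }\Omega,\qquad e:=\theta+\chi_{\{\theta>0\}},
\end{equation}
for every $t$. Equal Dirichlet data means $\theta^1=\theta^2$ on $\p\Omega$. Equal Neumann data means that $(u^1-u^2)(\cdot,t)\in H^1(\Omega)$ has zero normal derivative in the weak sense. In both cases $(u^1-u^2)(\cdot,t)\in H^2(\Omega)$. Since $\theta$ is continuous and $E_t$ is nonincreasing, $E_t=\{u(\cdot,t)=0\}$ for $t>0$.

\subsection{Estimates for the heat equation}

\begin{lem}\label{lem:flat}
Let $z$ be caloric in $Q_d$, with $z(\cdot,0)=0$. Then,
\[|z(0,t)|\leq Cd^{-\frac{n+2}2}\|z\|_{L^2(Q_d)}\,e^{-cd^2/|t|}\qquad\text{for }-d^2/4\leq t<0,\]
where $c,C>0$ depend only on $n$.
\end{lem}

\begin{proof}
We may take $d=1$ and $\|z\|_{L^2(Q_1)}=1$. By interior estimates, $|\p_t^jz(0,t)|\leq C^{j+1}(2j)!$ for $t\geq-\frac14$. Since $\p_t^jz(\cdot,0)=\Delta^jz(\cdot,0)=0$, Taylor's formula gives $|z(0,t)|\leq C(Cj|t|)^j$ for all $j$. We take $j$ to be the integer part of $(3C|t|)^{-1}$.
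\end{proof}

We also use backward uniqueness in a half-space.

\begin{thm}[{\cite[Theorem 5.1]{ESS03}}]\label{thm:ESS}
Let $z$ be a smooth solution of the heat equation in $\{x_n\geq a\}\times[-\tau,0]$, with $|z|\leq Ce^{C|x|^2}$ and $z(\cdot,0)=0$. Then $z\equiv0$.
\end{thm}

\subsection{The parabolic obstacle problem}

By \cite{Caf77,CF79}, if $u$ solves \eqref{eq:obstacle} in $Q_1$, then $D^2u$ is locally bounded and $u_t$ is continuous in $Q_1$. As $u$ is nondecreasing in time, it follows that $\{u=0\}=\{u_t=0\}$. Taking limits from earlier times, we also see that the equation holds on every time slice.

The next lemma says that the convex hull of the ice, slightly enlarged, was still frozen a little earlier.

\begin{lem}\label{lem:hull}
Let $u$ solve \eqref{eq:obstacle} in $Q_1$, with $u(0,0)=0$, and let
\[\K(r):=\operatorname{conv}\big\{x\in\overline B_r:u(x,-r^2)=0\big\}.\]
There are $C_0\geq2$ and $r_0\in(0,\frac12)$, depending on $u$, such that for all $r\leq r_0$,
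\[u(\cdot,-C_0^2r^2)=0\quad\text{in }\K(r)+\overline B_{r^2}.\]
In particular, $u(x,t)=0$ if $|x|\leq C_0^{-2}|t|$ and $-r_0^2\leq t\leq0$.
\end{lem}

\begin{proof}
Let $t_0=-r^2$ and $x_0=\sum\lambda_jx_j+a$, where the sum is a convex combination of points $x_j\in\overline B_r$ with $u(x_j,t_0)=0$, and $|a|\leq r^2$. The vectors $h_j=x_j-x_0$ satisfy $|h_j|\leq3r$ and $\sum\lambda_jh_j=-a$. For constants $A,B$ to be chosen, define in $Q:=Q_{1/4}(x_0,t_0)$
\[\bar u(x,t):=\sum\lambda_ju(x+h_j,t),\qquad\tilde u(x,t):=u(x,t-Ar^2),\]
\[v:=\bar u-\tilde u+Br^2(q-\tilde u),\qquad q:=\frac{|x-x_0|^2+t_0-t}{2n+1}.\]
For small $r$, these only involve values of $u$ in $Q_{1/2}$. The bound on $D^2u$ gives $\bar u\geq u-C_1r^2$. Since $\Ht\bar u\leq1=\Ht q$, we have $\Ht v\leq0$ in $\{\tilde u>0\}$. Moreover, $v\geq0$ on $\{\tilde u=0\}$.

On $\p_pQ$ we have $q\geq2b$, with $b:=\frac1{32(2n+1)}$. We distinguish two regions of $\p_pQ$:
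\begin{itemize}
\item Where $\tilde u\leq b$, we use $u\geq\tilde u$ to get $v\geq(Bb-C_1)r^2=0$, choosing $B=C_1/b$.
\item Where $\tilde u>b$, we use that $u_t\geq c_*>0$ on the compact set $\overline Q_{1/2}\cap\{u\geq b\}$. Then $v\geq(c_*A-C_1-B\sup_{Q_{1/2}}u)r^2\geq0$ if $A\geq3$ is large.
\end{itemize}
By the maximum principle, $0\leq v(x_0,t_0)=-(1+Br^2)\tilde u(x_0,t_0)$. This proves the lemma with $C_0^2=A+1$. The last assertion follows from $0\in\K(r)$.
\end{proof}

\subsection{Convex sets and polynomials}

All ellipsoids $\E$ are solid and centered at the origin. By John's theorem \cite{Joh48}, for every convex body $\K$ there are an ellipsoid $\E$ and a point $x_0$ such that $x_0+\E\subset\K\subset x_0+n\E$. If $0\in\K$, then $x_0\in n\E$.

\begin{lem}\label{lem:convex}
Let $\E$ be an ellipsoid with shortest semiaxis $\rho$, and let $x_0\in n\E$.
\begin{itemize}
\item[(a)] If $\K'\supset x_0+\E$ is convex and $|\K'|\leq A|\E|$, then $\K'\subset CA\,\E$.
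\item[(b)] If $P$ is a polynomial of degree at most $d$ and $\sigma\geq1$, then for all $j\geq0$
\[\sup_{\sigma\E}|D^jP|\leq C\sigma^d\rho^{-j}\sup_\E|P|,\qquad|\E|\sup_\E|P|\leq C\int_{x_0+\E}|P|.\]
\end{itemize}
The constant $C$ depends only on $n$ and $d$.
\end{lem}

\begin{proof}
A linear map of norm $1/\rho$ sends $\E$ onto the unit ball. For the ball, (a) holds because the convex hull of $B_1(x_0)$ and a point $x$ has volume at least $c|x-x_0|$, and (b) holds by equivalence of norms in finite dimension.
\end{proof}

\section{A log-convexity property}\label{sec:logconvex}

In this section we show that, once the harmonic function mentioned in the introduction is known to vanish on the ice, two solutions cannot merge.

\begin{prop}\label{prop:logconvex}
Let $u^1,u^2\geq0$ be continuous in $\overline\Omega\times[a,b]$, with continuous and nonnegative time derivatives. Set $E^i_t:=\{u^i(\cdot,t)=0\}$ and $f:=\chi_{E^2_t}-\chi_{E^1_t}$, and let $\phi\in C(\overline\Omega)$ vanish on $E^1_t\cup E^2_t$ for all $t\in(a,b]$. Assume that $z:=u^1-u^2-\phi$ satisfies
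\[z(\cdot,t)\in H^2(\Omega),\qquad\Delta z=z_t+f\quad\text{in }\Omega,\qquad\text{for all }t\in(a,b],\]
with either homogeneous Dirichlet or homogeneous Neumann conditions. Then, for $t\in(a,b)$,
\[\|z(\cdot,t)\|_{L^2(\Omega)}\leq\|z(\cdot,a)\|_{L^2(\Omega)}^{\frac{b-t}{b-a}}\,\|z(\cdot,b)\|_{L^2(\Omega)}^{\frac{t-a}{b-a}}.\]
\end{prop}

\begin{proof}
Define
\[H(t):=\int_\Omega z^2,\qquad I(t):=\int_\Omega|\nabla z|^2,\qquad J(t):=\int_\Omega fz=\int_{E^2_t}u^1+\int_{E^1_t}u^2.\]
The two expressions for $J$ agree because $\phi=0$ on the ice. Then $H\in C^1$ and
\[D:=I+J=-\int_\Omega zz_t=-\tfrac12H'.\]
In particular, $D$ is continuous and nonnegative.

For $a<s<t$, the boundary condition gives
\[I(t)-I(s)=-\int_\Omega\big(\Delta z(t)+\Delta z(s)\big)\big(z(t)-z(s)\big).\]
The function $\Delta z=z_t+f$ is bounded. Since the sets $E^i_t$ are nested, it is continuous in $L^2(\Omega)$ except at countably many times. Hence $I$ is Lipschitz, and $I'=-2\int_\Omega(z_t^2+fz_t)$ almost everywhere.

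Next, since $u^i_t=0$ on $E^i_t$, we have
\[\int_\Omega fz_t=\int_{E^2_t}u^1_t+\int_{E^1_t}u^2_t\geq0.\]
As the ice shrinks,
\[\int_{E^2_t}u^1(t)-\int_{E^2_s}u^1(s)\leq\int_{E^2_t}\big(u^1(t)-u^1(s)\big)\leq\int_s^t\!\int_{E^2_\tau}u^1_t\,dx\,d\tau.\]
The same holds with the indices exchanged, so $J(t)-J(s)\leq\int_s^t\int_\Omega fz_t$. Adding up,
\[D(t)-D(s)\leq-2\int_s^t\!\int_\Omega z_t^2.\]
Thus, on any interval where $H>0$, we have in the sense of distributions
\[\Big(\frac DH\Big)'\leq\frac2{H^2}\bigg(\Big(\int_\Omega zz_t\Big)^2-\int_\Omega z^2\int_\Omega z_t^2\bigg)\leq0.\]
That is, $\log H$ is convex there, and so $H$ cannot tend to zero at the right endpoint. Since $H$ is nonincreasing, either $H\equiv0$, or $H>0$ and $\log H$ is convex in $[a,b]$.
\end{proof}

\section{Test functions}\label{sec:test}

We need two families of solutions to $\Ht^*\psi=0$. Both oscillate in one direction, and as a consequence they are very small in the distant past. The first one consists of Gaussians with a complex center.

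\begin{lem}\label{lem:gauss}
Let $\ell\geq2$. For $-\ell^2\leq t\leq0$ and $e\in\mathbb S^{n-1}$, define
\[\beta:=\frac{\ell^2}{\ell^2-t}\in[\tfrac12,1],\qquad W:=\beta^{n/2}\exp\Big(\beta t-\frac{|x|^2}{4(\ell^2-t)}\Big),\qquad\psi_e:=W\cos(\beta\,e\cdot x).\]
Then $\Ht^*\psi_e=0$, $W\leq1$, and $|\nabla\psi_e|\leq3W$ for $|x|\leq3\ell^2$. Moreover, $W\leq e^{-\ell^2/2}$ if $t=-\ell^2$ or $|x|\geq2\ell^2$.
\end{lem}

\begin{proof}
Let $s=\ell^2-t$ and $\xi=x-2i\ell^2e$. Then $\psi_e$ is the real part of
\[\ell^n\exp(-\ell^2)\,s^{-n/2}\exp(-\xi\cdot\xi/4s),\]
which solves $\p_s=\Delta$. The bounds are immediate.
\end{proof}

The second family approximates harmonic polynomials on thin ellipsoids. Let
\begin{equation}\label{eq:omega}
G(x',t):=(1-t)^{-\frac{n-1}2}\exp\Big(-\frac{|x'|^2}{4(1-t)}\Big),\qquad\omega:=e^tG,\qquad t\leq0,
\end{equation}
so that $\Ht^*G=0$ and $\Ht^*\omega=\omega$.

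\begin{lem}\label{lem:test}
Let $P$ be a harmonic polynomial of degree at most $d$, and $\|P\|:=\sup_{B_1}|P|$. There is a smooth solution of $\Ht^*\psi=0$ in $\R^n\times(-\infty,0]$ with the following properties.
\begin{itemize}
\item[(a)] $|\psi|+|\nabla\psi|\leq C(1+|x|+|t|)^C\|P\|\,\omega$.
\item[(b)] Let $\E\subset\overline B_1$ be an ellipsoid whose shortest semiaxis has length $\rho$ and direction $e_n$, and let $\sigma\geq1$. Then $g:=\psi-\omega P$ satisfies
\[|g|+|g_t|+\rho|\nabla g|\leq C\sigma^C\rho\,\sup_\E|P|\qquad\text{in }\sigma\E\times(-\infty,0].\]
\end{itemize}
The constant $C$ depends only on $n$ and $d$.
\end{lem}

\begin{proof}
\noindent\textit{Step 1.} We construct $\psi$ so that $g=\p_ng=0$ on $\{x_n=0\}$.

We have $x_iG=-2(1-t)\p_iG$ for $i<n$. By induction, the product of $G$ and any polynomial in $x'$ is a finite linear combination of functions $t^j\p_{x'}^\alpha G$. Now, the functions
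\[\p_\lambda^j\Big[e^{\lambda t}\cos(\sqrt\lambda\,x_n)\Big]_{\lambda=1}\p_{x'}^\alpha G,\qquad\p_\lambda^j\bigg[e^{\lambda t}\frac{\sin(\sqrt\lambda\,x_n)}{\sqrt\lambda}\bigg]_{\lambda=1}\p_{x'}^\alpha G\]
solve $\Ht^*\psi=0$. Their Cauchy data on $\{x_n=0\}$ are $(t^je^t\p_{x'}^\alpha G,0)$ and $(0,t^je^t\p_{x'}^\alpha G)$, respectively. Hence, a finite combination $\psi$ of them, depending linearly on $P$, has Cauchy data $(\omega P,\omega\p_nP)$. It satisfies (a), and the same bound holds for its derivatives of any fixed order.

\noindent\textit{Step 2.} We prove (b). Since $P$ is harmonic,
\[\p_n^2g=-(\p_t+\Delta_{x'})g-\omega P-2\nabla_{x'}\omega\cdot\nabla_{x'}P.\]
We differentiate in $x_n$ and argue by induction on $j$. This gives, for $j\geq2$,
\[\p_n^jg(x',0,t)=\sum_{|\alpha|\leq j-1}c_{j,\alpha}(x',t)\,\p^\alpha P(x',0),\]
where each $c_{j,\alpha}$ is a fixed linear combination of derivatives of $\omega$. These coefficients and their derivatives are bounded.

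Let $M=\sup_\E|P|$ and $x\in\sigma\E$. Then $|x_n|\leq\sigma\rho$, $|x|\leq\sigma$, and $(x',0)\in\sigma\E$. By Lemma \ref{lem:convex}(b), at $(x',0,t)$ we have
\[|\p_n^jg|+|\p_t\p_n^jg|+\rho|\nabla_{x'}\p_n^jg|\leq C\sigma^d\rho^{1-j}M,\qquad2\leq j\leq d+1.\]
Moreover, $B_1\subset\rho^{-1}\E$ implies $\|P\|\leq C\rho^{-d}M$. By Step 1, the same quantities with $j=d+2$ are then at most $C\sigma^C\rho^{-d}M$ along the segment from $(x',0)$ to $x$. Now (b) follows from Taylor's formula in $x_n$, applied to $g$, $g_t$, $\nabla_{x'}g$ and $\p_ng$.
\end{proof}

\section{The ice at small scales}\label{sec:scales}

In this section and in Section \ref{sec:visible}, $u^1$ and $u^2$ are as in Theorem \ref{thm:local}. We set
\[w:=u^1-u^2,\qquad\phi:=w(\cdot,0),\qquad z:=w-\phi,\qquad f:=\chi_{\{u^2=0\}}-\chi_{\{u^1=0\}}.\]
The two solutions have the same time derivative at $t=0$, and hence the same zero set at that time. So $u^2(0,0)=0$, the function $\phi$ is harmonic in $B_1$, and
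\begin{equation}\label{eq:z}
\Ht z=f,\qquad z(\cdot,0)=0,\qquad fw=|w|\ \text{ on }\{u^1=0\}\cup\{u^2=0\}.
\end{equation}
In particular, $fw\geq0$ everywhere. \emph{We assume, looking for a contradiction, that $\phi\not\equiv0$.} Since $\phi$ is analytic and vanishes on the ice at time $0$,
\begin{equation}\label{eq:null}
|\{u^i(\cdot,0)=0\}|=0.
\end{equation}
We fix $C_0$ and $r_0$ so that Lemma \ref{lem:hull} holds for both solutions.

\subsection{Choice of scales}

The rescaling at scale $r$ replaces each of the functions $v=u^i,w,\phi,z$ by $r^{-2}v(r\,\cdot,r^2\cdot)$, and $f$ by $f(r\,\cdot,r^2\cdot)$. It preserves \eqref{eq:z}.

\begin{prop}\label{prop:scales}
There are $r_k\to0$ and constants $c,C>0$ such that the following holds for the functions rescaled at scale $r_k$, for $R:=r_0/r_k$, and for all $L\in[1,R]$.
\begin{itemize}
\item[(i)] We have $|z|\leq C|t|$ in $Q_R$. The number $\delta\geq0$ defined by
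\[\delta^2:=\iint_{Q_1}\big(|\nabla z|^2+fw+z^2\big)\]
satisfies $cR^{-C}\leq\delta\leq C$, and $\iint_{Q_L}\big(|\nabla z|^2+fw+z^2\big)\leq CL^C\delta^2$.
\item[(ii)] For $i=1,2$, there are an ellipsoid $\E_i\subset\overline B_1$ and a point $x^i\in n\E_i$ such that $x^i+\E_i\subset\overline B_1$,
\[u^i=0\quad\text{in }\ \mathcal I_i:=(x^i+\E_i)\times(-C_0^2-1,-C_0^2),\]
and $\{u^i=0\}\cap Q_L\subset(CL^C\E_i)\times\R$.
\item[(iii)] The shortest semiaxis $\rho_i$ of $\E_i$ satisfies $\rho_i\geq c/R$, and $\rho_i\to0$ as $k\to\infty$.
\end{itemize}
\end{prop}

\begin{proof}
We start in the original variables. Let $\K_i(r)$ be the set of Lemma \ref{lem:hull} for $u^i$, and define
\[\mathcal D(r):=\iint_{Q_r}\big(r^2|\nabla z|^2+r^2fw+z^2\big),\qquad\Theta(r):=\mathcal D(r)\,|\K_1(r)|\,|\K_2(r)|.\]
The three factors of $\Theta$ are nondecreasing and bounded on $(0,r_0]$. By Lemma \ref{lem:hull}, both solutions vanish in $B_{cr^2}\times[-r^2,-r^2/2]$. Hence $\K_i(r)\supset B_{cr^2}$, and $z=-\phi$ in that cylinder. Since $\phi$ vanishes to finite order, each factor is bounded below by a power of $r$. So there is $N$ such that $r^{-N}\Theta(r)\to\infty$ as $r\to0$.

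Choose $r_k\in[1/k,r_0]$ at which $r^{-N}\Theta(r)$ is at least half of its supremum over this interval. Then $r_k\to0$, and $\Theta(Lr_k)\leq2L^N\Theta(r_k)$ for $L\in[1,R]$. By monotonicity, the same inequality holds for each of the three factors.

Since $\delta^2=r_k^{-n-6}\mathcal D(r_k)$, this gives the lower bound for $\delta$ and the growth estimate in (i). The other bounds in (i) follow from the boundedness of $u^i_t$ and $D^2u^i$, because $u^i$ and $\nabla u^i$ vanish at $(0,t)$ for all $t\leq0$.

For (ii), let $x^i+\E_i$ be the John ellipsoid of $r_k^{-1}\K_i(r_k)\subset\overline B_1$. Then $u^i=0$ in $\mathcal I_i$ by Lemma \ref{lem:hull}. The spatial projection of the rescaled set $\{u^i=0\}\cap Q_L$ lies in $r_k^{-1}\K_i(Lr_k)$. This convex set contains $x^i+\E_i$ and has volume at most $CL^N|\E_i|$, so Lemma \ref{lem:convex}(a) applies.

Finally, $\K_i(r_k)\supset B_{cr_k^2}$ gives $\rho_i\geq c/R$. In the original variables, $u^i(\cdot,-C_0^2r_k^2)$ vanishes in a ball of radius $\rho_ir_k$ contained in $\overline B_{r_k}$. In this ball,
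\[0\leq u^i(\cdot,0)\leq C_0^2r_k^2\sup_{Q_{C_0r_k}}u^i_t=o(r_k^2),\]
since $u^i_t$ is continuous and vanishes at the origin. On the other hand, $\Delta u^i(\cdot,0)\geq1$ almost everywhere by \eqref{eq:null}. So the supremum of $u^i(\cdot,0)$ in the ball is at least $(\rho_ir_k)^2/2n$, and $\rho_i\to0$.
\end{proof}

From now on, all functions are rescaled at scale $r_k$, and $k$ is large. We omit $k$ from the notation; constants do not depend on it, and $o(1)$ refers to $k\to\infty$. We set
\[\bar\rho:=\max\{\rho_1,\rho_2\},\qquad\ell:=|\log\bar\rho|\to\infty.\]
By (iii), $\ell\leq C\log R$, so Proposition \ref{prop:scales} applies with $L$ equal to any fixed multiple of $\ell^2$.

\subsection{The two pieces of ice are comparable}

So far $\E_1$ and $\E_2$ are unrelated, and they might be thin in different directions. We now exclude this.

\begin{lem}\label{lem:compare}
After exchanging $u^1$ and $u^2$ if necessary, $\E_2\subset\ell^C\E_1$.
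\end{lem}

\begin{proof}
Let $W$, $\beta$ and $\psi_e$ be as in Lemma \ref{lem:gauss}. Let $\zeta(x)\in[0,1]$ be a cutoff that equals $1$ in $B_{2\ell^2}$ and is supported in $B_{3\ell^2}$, with bounded first and second derivatives. Integrating over $-\ell^2<t<0$, define
\[V_i:=\iint_{\{u^i=0\}}\zeta W,\qquad A_i(e):=\iint_{\{u^i=0\}}\zeta W\big(1-\cos(\beta\,e\cdot x)\big).\]
By \eqref{eq:z},
\[\iint f\zeta\psi_e=\iint z\,(\psi_e\Delta\zeta+2\nabla\zeta\cdot\nabla\psi_e)+\int_{\{t=-\ell^2\}}z\zeta\psi_e.\]
On the right, $|z|\leq C\ell^2$ and $W\leq e^{-\ell^2/2}$. Therefore, for all $e\in\mathbb S^{n-1}$,
\begin{equation}\label{eq:moments}
\big|(V_1-V_2)-(A_1(e)-A_2(e))\big|\leq\varepsilon:=\ell^Ce^{-\ell^2/2}.
\end{equation}
Notice that $\varepsilon$ is smaller than any fixed power of $\bar\rho$.

Let $h_i(e):=\max_{x\in\E_i}x\cdot e$ be the support function of $\E_i$. We use Proposition \ref{prop:scales}(ii), together with the fact that $\zeta W\geq c$ and $1-\cos(\beta\,e\cdot x)\geq c(e\cdot x)^2$ on $\mathcal I_i$. This yields
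\begin{equation}\label{eq:VA}
c|\E_i|\leq V_i\leq\ell^C|\E_i|,\qquad c|\E_i|\,h_i(e)^2\leq A_i(e)\leq\ell^CV_i\,h_i(e)^2.
\end{equation}
Also, $c\rho_i^n\leq|\E_i|\leq C\rho_i$.

We label the solutions so that $V_1\geq V_2$. Then $V_1\geq c\bar\rho^{\,n}$. Taking in \eqref{eq:moments} a direction with $h_1(e)=\rho_1$, we find
\[V_1-V_2\leq A_1(e)+\varepsilon\leq\ell^C\bar\rho^{\,2}V_1+\varepsilon\leq\tfrac12V_1.\]
Hence $V_2\leq V_1\leq2V_2$. By \eqref{eq:VA}, it follows that $V_1\leq\ell^C|\E_2|$, and that $|\E_1|$, $|\E_2|$ and $\rho_1$ are all at least $\bar\rho^{\,n+1}$.

For an arbitrary direction, \eqref{eq:moments} and $V_1\geq V_2$ give $A_2(e)\leq A_1(e)+\varepsilon$. Using \eqref{eq:VA} again, and $h_1(e)\geq\rho_1$,
\[h_2(e)^2\leq\ell^Ch_1(e)^2+C\varepsilon\bar\rho^{\,-n-1}\leq2\ell^Ch_1(e)^2.\]
This is the desired inclusion.
\end{proof}

We now write $\E:=\E_1$ and $\rho:=\rho_1$, and we rotate the coordinates so that the shortest axis of $\E$ has direction $e_n$. By Lemma \ref{lem:compare}, $\ell^{-C}\bar\rho\leq\rho\leq\bar\rho$. Thus, for all fixed $a,b>0$,
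\begin{equation}\label{eq:small}
\ell^b\rho^a\to0,\qquad e^{-a\ell^2}\rho^{-b}\to0.
\end{equation}
We also fix $L:=\ell^2$. There is $\sigma$, with $1\leq\sigma\leq\ell^C$, such that
\begin{equation}\label{eq:slab}
\big(\{u^1=0\}\cup\{u^2=0\}\big)\cap Q_{3L}\subset\sigma\E\times\R\subset\{|x_n|\leq\sigma\rho\},
\end{equation}
and $\sigma\rho\to0$. In particular, $z$ is caloric in $Q_{3L}\cap\{|x_n|>\sigma\rho\}$.

\subsection{The scattered field is small}

By Proposition \ref{prop:scales}(i) and the trace inequality on the hyperplanes $\{x_n=\text{const}\}$, for every fixed $A\geq1$ we have
\begin{equation}\label{eq:trace}
\iint_{Q_A\cap\{|x_n|\leq s\}}z^2\leq C_A\,s\,\delta^2\qquad\text{for all }s>0.
\end{equation}

\begin{lem}\label{lem:zsmall}
For every fixed $A\geq1$, $\iint_{Q_A}z^2=o(\delta^2)$.
\end{lem}

\begin{proof}
We use \eqref{eq:slab}, Proposition \ref{prop:scales}(i) and interior estimates. Every subsequence of $z/\delta$ has a further subsequence that converges, locally smoothly in $\{x_n\neq0\}\times(-\infty,0]$, to a caloric function $z_\infty$. This function vanishes at $t=0$ and has polynomial growth in $\{|x_n|\geq s\}$, for each $s>0$. By Theorem \ref{thm:ESS}, $z_\infty\equiv0$. Together with \eqref{eq:trace}, this gives $\limsup\delta^{-2}\iint_{Q_A}z^2\leq C_As$ for all $s>0$.
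\end{proof}

\section{Backward uniqueness}\label{sec:proofs}

\subsection{The energy absorbed by the ice}\label{sec:visible}

We keep the notation of Section \ref{sec:scales}. Let $\omega$ be as in \eqref{eq:omega}, and let $\zeta(x,t)\in[0,1]$ be a smooth cutoff that equals $1$ in $Q_L$ and has compact support in $Q_{2L}$. We take its derivatives up to order two bounded independently of $k$. The following is the key estimate.

\begin{lem}\label{lem:key}
We have $\iint\zeta\omega f\phi=o(\delta^2)$.
\end{lem}

\begin{proof}
\noindent\textit{Step 1.} We replace $\phi$ by a polynomial, and we bound it on $\E$.

Let $P$ be the Taylor polynomial of $\phi$ of degree $d$ at the origin, which is harmonic. Recalling the rescaling, $|\phi-P|\leq C_dR^{1-d}L^{d+1}$ in $B_{2L}$. We have $L\leq C(\log R)^2$, and $\rho\delta^2\geq cR^{-C}$ with constants independent of $d$. Hence we can fix $d$ such that, for large $k$,
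\begin{equation}\label{eq:taylor}
|\phi-P|\leq\rho\,\delta^2\quad\text{in }B_{2L}.
\end{equation}

Let $M:=\sup_\E|P|$. In $\mathcal I_1$ we have $u^1=0$, and thus $|\phi|\leq|w|+|z|=fw+|z|$. Moreover, $\mathcal I_1\subset Q_{C_0+1}\cap\{|x_n|\leq(n+1)\rho\}$. We combine Lemma \ref{lem:convex}(b), \eqref{eq:taylor}, Proposition \ref{prop:scales}(i) and \eqref{eq:trace} to get
\begin{equation}\label{eq:M}
M|\E|\leq C\iint_{\mathcal I_1}|P|\leq C\max\big\{\delta^2,\ \rho^{1/2}|\E|^{1/2}\delta\big\}.
\end{equation}
Since $|\E|\geq c\rho^n$ and $\delta\leq C$, this also gives
\begin{equation}\label{eq:normP}
\|P\|\leq C\rho^{-d}M\leq C\rho^{-d-n}\delta.
\end{equation}
Let $\psi$ and $g=\psi-\omega P$ be the functions of Lemma \ref{lem:test}. Then
\begin{equation}\label{eq:split}
\iint\zeta\omega f\phi=\iint\zeta f\psi-\iint\zeta fg+\iint\zeta\omega f(\phi-P).
\end{equation}
The last term is at most $\ell^C\rho\,\delta^2=o(\delta^2)$ in absolute value, by \eqref{eq:taylor} and \eqref{eq:small}.

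\noindent\textit{Step 2.} We show that $\iint\zeta f\psi=o(\delta^2)$.

By \eqref{eq:z} and Lemma \ref{lem:test}(a),
\[\Big|\iint\zeta f\psi\Big|=\Big|\iint z\,\big(\psi\,\Ht^*\zeta+2\nabla\zeta\cdot\nabla\psi\big)\Big|\leq\ell^C\|P\|\iint_{Q_{2L}\setminus Q_L}|z|\,\omega.\]
We distinguish three regions, which cover $Q_{2L}\setminus Q_L$:
\begin{itemize}
\item If $|t|\geq L$, then $\omega\leq e^{-L}$.
\item If $|t|\leq L$ and $|x'|\geq L/2$, then $\omega\leq e^{-L/32}$.
\item If $|t|\leq L$ and $|x_n|\geq L/2$, then $z$ is caloric in $Q_{L/4}(x,0)\subset Q_{3L}$ by \eqref{eq:slab}. Lemma \ref{lem:flat} gives $|z(x,t)|\leq\ell^Ce^{-cL}\delta$, and $\omega\leq1$.
\end{itemize}
Since $\|z\|_{L^2(Q_{2L})}\leq\ell^C\delta$, the last integral is at most $\ell^Ce^{-c\ell^2}\delta$. The claim follows from \eqref{eq:normP} and \eqref{eq:small}.

\noindent\textit{Step 3.} We show that $\iint\zeta fg=o(\delta^2)$, by estimating it in two ways.

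First, $|f|\leq1$, and $\zeta f$ is supported in $\sigma\E\times[-4L^2,0]$. So Lemma \ref{lem:test}(b) gives
\begin{equation}\label{eq:first}
\Big|\iint\zeta fg\Big|\leq\ell^C\rho\,M|\E|.
\end{equation}
Second, let $\kappa(x)\in[0,1]$ be a smooth cutoff that equals $1$ in $\sigma\E$ and is supported in $2\sigma\E$, with $|\nabla\kappa|\leq C/\rho$. By Lemma \ref{lem:test}(b), the function $\varphi:=\zeta\kappa g$ satisfies $|\nabla\varphi|+|\varphi_t|\leq\ell^CM$. Its support has measure at most $\ell^C|\E|$. Therefore,
\begin{equation}\label{eq:second}
\Big|\iint\zeta fg\Big|=\Big|\iint\varphi\,\Ht z\Big|=\Big|\iint\big(z\varphi_t-\nabla z\cdot\nabla\varphi\big)\Big|\leq\ell^CM|\E|^{1/2}\delta.
\end{equation}
If the maximum in \eqref{eq:M} is $\delta^2$ we use \eqref{eq:first}, and otherwise we use \eqref{eq:second}. In both cases,
\[\Big|\iint\zeta fg\Big|\leq\ell^C\rho^{1/2}\delta^2=o(\delta^2).\]
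In view of \eqref{eq:split}, the proof is complete.
\end{proof}

\subsection{Proof of the main results}

We begin with the local theorem.

\begin{proof}[Proof of Theorem \ref{thm:local}]
Assume that $\phi\not\equiv0$, so that Section \ref{sec:scales} and Lemma \ref{lem:key} apply. Let $\xi(x_n)\in[0,1]$ be a fixed smooth function that equals $1$ in $[-1,1]$ and is supported in $[-2,2]$, and set $\eta:=\zeta\omega\xi$. By \eqref{eq:slab}, $\eta f=\zeta\omega f$. We write $f\phi=fw-z\,\Ht z$ and integrate by parts, using $z(\cdot,0)=0$:
\begin{equation}\label{eq:energy}
\iint\eta\,\big(|\nabla z|^2+fw\big)=\iint\zeta\omega f\phi+\frac12\iint z^2\,\Ht^*\eta.
\end{equation}
The first term on the right is $o(\delta^2)$ by Lemma \ref{lem:key}.

For the second one, note that $(1-t)+\frac{|x'|^2}{4(1-t)}\geq|x'|$. This gives $\omega\leq Ce^{-(|x'|+|t|)/2}$, and hence $|\Ht^*\eta|\leq Ce^{-(|x|+|t|)/4}$. We sum the growth estimate of Proposition \ref{prop:scales}(i) over dyadic scales. For every fixed $A\geq1$, we get
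\[\iint z^2\,|\Ht^*\eta|\leq C\iint_{Q_A}z^2+Ce^{-cA}\delta^2.\]
By Lemma \ref{lem:zsmall}, and since $A$ is arbitrary, this term is $o(\delta^2)$ too.

The integrand on the left of \eqref{eq:energy} is nonnegative, and $\eta\geq c$ in $Q_1$. Using Lemma \ref{lem:zsmall} once more, we conclude that
\[\delta^2=\iint_{Q_1}\big(|\nabla z|^2+fw+z^2\big)=o(\delta^2).\]
This contradicts $\delta>0$. Hence $\phi\equiv0$.
\end{proof}

The global result follows by combining this with log-convexity.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $t_*\in[0,T]$ be the smallest time such that $\theta^1=\theta^2$ in $\overline\Omega\times[t_*,T]$, and assume that $t_*>0$. Let $u^i=\int_0^t\theta^i$, and define
\[K:=E^1_{t_*}=E^2_{t_*},\qquad\phi:=(u^1-u^2)(\cdot,t_*).\]
We claim that $\phi$ vanishes in a neighborhood, relative to $\overline\Omega$, of each point $x_0\in K$.

If $x_0\in\p\Omega$, then $x_0\in\operatorname{int}K$ by \eqref{eq:nowait}, and $\phi=0$ on $K$. If $x_0\in\Omega$, then by \eqref{eq:nowait} there is a ball $B\subset\Omega\cap E^1_0\cap E^2_0$ centered at $x_0$. By \eqref{eq:integrated}, both $u^1$ and $u^2$ solve \eqref{eq:obstacle} in $B\times(0,t_*]$. They vanish at $(x_0,t_*)$ and have the same time derivative at time $t_*$. So the claim follows from Theorem \ref{thm:local}, after a translation and a rescaling.

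As $t\uparrow t_*$, the compact sets $E^i_t$ decrease to $K$. Hence there is $a\in(0,t_*)$ such that $\phi=0$ on $E^1_t\cup E^2_t$ for all $t\in[a,t_*]$. The function $z:=u^1-u^2-\phi$ has homogeneous boundary data. The two enthalpies agree at time $t_*$, so \eqref{eq:integrated} gives
\[\Delta z=e^1-e^2=z_t+\chi_{E^2_t}-\chi_{E^1_t}.\]
Since $z(\cdot,t_*)=0$, Proposition \ref{prop:logconvex} implies that $z=0$ in $\overline\Omega\times[a,t_*]$. Then $\theta^1-\theta^2=z_t=0$ there, which contradicts the minimality of $t_*$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ball}]
Let $U$ be the connected component of the set $\{x\in\Omega:\theta^1(x,T)>0,\ \theta^2(x,T)>0\}$ that contains the given ball. Both $\theta^i(\cdot,T)$ are real analytic in $U$, so they agree in $\overline U$. At each point of $\Omega\cap\p U$ one of them vanishes, and therefore both do. Thus $U$ is a connected component of each of the two water regions, and by assumption it is equal to both. Hence $\theta^1(\cdot,T)=\theta^2(\cdot,T)$ in $\Omega$, and Theorem \ref{thm:main} applies.
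\end{proof}

Finally, we construct the example with a mushy region.

\begin{proof}[Proof of Proposition \ref{prop:mushy}]
Let $h\in C_c^\infty((0,1))$ be nonzero, with $|h^{(j)}|\leq C^{j+1}(j!)^{3/2}$ for all $j$. As in Tychonoff's example \cite{Tyc35}, the function
\[\Theta_\varepsilon(x,t):=\frac12\big(\exp(1+t-x)-1\big)+\varepsilon\sum_{j\geq0}h^{(j)}(t)\frac{x^{2j+1}}{(2j+1)!}\]
is smooth and caloric. It does not depend on $\varepsilon$ at $x=0$, nor for $t$ close to $0$ or $1$.

For small $\varepsilon\geq0$, we have $\p_x\Theta_\varepsilon<0$ in $[0,3]\times[0,1]$. So $\Theta_\varepsilon(\cdot,t)$ has a unique zero $s_\varepsilon(t)$ in $[0,3]$, which is $C^1$-close to $1+t$, with $s_\varepsilon(0)=1$ and $s_\varepsilon(1)=2$. Define $\Lambda_\varepsilon:[1,3]\to(0,1)$ by
\[\Lambda_\varepsilon(s_\varepsilon(t)):=-\frac{\p_x\Theta_\varepsilon(s_\varepsilon(t),t)}{s_\varepsilon'(t)}=\frac12+O(\varepsilon),\qquad\Lambda_\varepsilon:=\frac12\quad\text{in }[2,3].\]
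Set $e_\varepsilon:=1+\Theta_\varepsilon$ for $x<s_\varepsilon(t)$, and $e_\varepsilon:=1-\Lambda_\varepsilon(x)$ for $x>s_\varepsilon(t)$. The definition of $\Lambda_\varepsilon$ is the Rankine--Hugoniot condition, so $e_\varepsilon$ is a weak solution. The boundary values of the temperature and $e_\varepsilon(\cdot,1)$ do not depend on $\varepsilon$. However, the temperatures near $x=0$ do, at all times with $h(t)\neq0$.
\end{proof}

\begin{thebibliography}{GMT22}

\bibitem[AN67]{AN67} S. Agmon, L. Nirenberg, \textit{Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space}, Comm. Pure Appl. Math. \textbf{20} (1967), 207--229.

\bibitem[Bla06]{Bla06} A. Blanchet, \textit{On the singular set of the parabolic obstacle problem}, J. Differential Equations \textbf{231} (2006), 656--672.

\bibitem[BL21]{BL21} E. Bl{\aa}sten, H. Liu, \textit{Scattering by curvatures, radiationless sources, transmission eigenfunctions, and inverse scattering problems}, SIAM J. Math. Anal. \textbf{53} (2021), 3801--3837.

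\bibitem[Caf77]{Caf77} L. Caffarelli, \textit{The regularity of free boundaries in higher dimensions}, Acta Math. \textbf{139} (1977), 155--184.

\bibitem[Caf78]{Caf78} L. Caffarelli, \textit{Some aspects of the one-phase Stefan problem}, Indiana Univ. Math. J. \textbf{27} (1978), 73--77.

\bibitem[CF79]{CF79} L. Caffarelli, A. Friedman, \textit{Continuity of the temperature in the Stefan problem}, Indiana Univ. Math. J. \textbf{28} (1979), 53--70.

\bibitem[Col25]{Col25} G. Colombo, \textit{Generic regularity in time for solutions of the Stefan problem in $4+1$ dimensions}, arXiv:2504.11876 (2025).

\bibitem[Col74]{Col74} D. Colton, \textit{The inverse Stefan problem for the heat equation in two space variables}, Mathematika \textbf{21} (1974), 282--286.

\bibitem[DH25]{DH25} J. M. Daniels-Holgate, O. Hershkovits, \textit{Backwards uniqueness for mean curvature flow with asymptotically conical singularities}, preprint (2025).

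\bibitem[Duv73]{Duv73} G. Duvaut, \textit{R\'esolution d'un probl\`eme de Stefan (fusion d'un bloc de glace \`a z\'ero degr\'e)}, C. R. Acad. Sci. Paris \textbf{276} (1973), 1461--1463.

\bibitem[ESS03]{ESS03} L. Escauriaza, G. Seregin, V. \v Sver\'ak, \textit{$L_{3,\infty}$-solutions of the Navier--Stokes equations and backward uniqueness}, Russian Math. Surveys \textbf{58} (2003), 211--250.

\bibitem[FRS24]{FRS24} A. Figalli, X. Ros-Oton, J. Serra, \textit{The singular set in the Stefan problem}, J. Amer. Math. Soc. \textbf{37} (2024), 305--389.

\bibitem[FRT25]{FRT25} G. Fioravanti, X. Ros-Oton, C. Torres-Latorre, \textit{Extinction rates for nonradial solutions to the Stefan problem}, arXiv:2504.06971 (2025).

\bibitem[GMT22]{GMT22} C. Ghanmi, S. Mani-Aouadi, F. Triki, \textit{Recovering the initial condition in the one-phase Stefan problem}, Discrete Contin. Dyn. Syst. Ser. S \textbf{15} (2022).

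\bibitem[Gol97]{Gol97} N. L. Gol'dman, \textit{Inverse Stefan Problems}, Kluwer, Dordrecht, 1997.

\bibitem[HR19]{HR19} M. Had\v zi\'c, P. Rapha\"el, \textit{On melting and freezing for the 2D radial Stefan problem}, J. Eur. Math. Soc. \textbf{21} (2019), 3259--3341.

\bibitem[HV97]{HV97} M. A. Herrero, J. J. L. Vel\'azquez, \textit{On the melting of ice balls}, SIAM J. Math. Anal. \textbf{28} (1997), 1--32.

\bibitem[Ike07]{Ike07} M. Ikehata, \textit{An inverse source problem for the heat equation and the enclosure method}, Inverse Problems \textbf{23} (2007), 183--202.

\bibitem[Joh48]{Joh48} F. John, \textit{Extremum problems with inequalities as subsidiary conditions}, Studies and Essays Presented to R. Courant, Interscience, New York, 1948, 187--204.

\bibitem[KN77]{KN77} D. Kinderlehrer, L. Nirenberg, \textit{Regularity in free boundary problems}, Ann. Sc. Norm. Sup. Pisa \textbf{4} (1977), 373--391.

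\bibitem[Kot10]{Kot10} B. Kotschwar, \textit{Backwards uniqueness for the Ricci flow}, Int. Math. Res. Not. (2010), 4064--4097.

\bibitem[KW26]{KW26} D. Kriventsov, G. S. Weiss, \textit{A complete classification of singularities for radial solutions of the Stefan problem}, arXiv:2610.05434 (2026).

\bibitem[LM60]{LM60} J.-L. Lions, B. Malgrange, \textit{Sur l'unicit\'e r\'etrograde dans les probl\`emes mixtes paraboliques}, Math. Scand. \textbf{8} (1960), 277--286.

\bibitem[Nov38]{Nov38} P. S. Novikov, \textit{Sur le probl\`eme inverse du potentiel}, Dokl. Akad. Nauk SSSR \textbf{18} (1938), 165--168.

\bibitem[Tyc35]{Tyc35} A. Tychonoff, \textit{Th\'eor\`emes d'unicit\'e pour l'\'equation de la chaleur}, Mat. Sb. \textbf{42} (1935), 199--216.

\end{thebibliography}

\end{document}
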